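\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Convergence in Total Variation for the topology of\\ excursion sets of random waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a local Central Limit Theorem for the number of connected components, the
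higher Betti numbers and the Euler characteristic of excursion sets of monochromatic
random waves: at high energy, their laws approach a discretized Gaussian in Total
Variation distance. The theorem covers random hyperspherical harmonics in every
dimension $d\ge2$, and random waves on every closed Riemannian manifold. It applies at
almost every non-zero level (at every one when $d=2$), provided that the leading
variance constant does not vanish. The proof replaces Malliavin integration by parts
with two comparisons, each involving only boundedly many critical points. One of them
also works at level zero, and gives the equidistribution in residue classes of the
number of nodal domains of a random spherical harmonic of even degree.
\end{abstract}

\noindent Mathematics Subject Classification 60G60, 60F05, 60D05, 58J50.

\tableofcontents

\section{Introduction}

A random hyperspherical harmonic $T_\ell$ is a standard Gaussian element of the
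$\ell$th Laplace eigenspace on $\Sp^d$. Its geometry is usually described through the
excursion sets $\{T_\ell\ge u\}$. For statistics that are integrals of a local density,
the high energy fluctuations can be read off the Wiener chaos expansion. This gives
Central Limit Theorems (CLTs) in Wasserstein distance for the excursion volume \cite{MR}
and, on $\Sp^2$, for the Euler characteristic \cite{CM}.

Caramellino, Giorgio and Rossi \cite{CGR} asked whether such theorems persist in
stronger metrics. Using the regularization lemmas of \cite{BCP}, they obtained
convergence in Total Variation for integrals of smooth functions of $T_\ell$.
Topological statistics lie outside this theory. They are integer valued, so they have
no Malliavin derivative, and convergence in Total Variation can only mean a local limit
theorem on a lattice. Moreover, Betti numbers are not integrals of a local density.

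Even weak limit theorems are delicate for these non-local statistics. The law of large
numbers for nodal domains is due to Nazarov and Sodin \cite{NS1}. CLTs are available
for fields with fast decay of correlations \cite{BMM3,HL,McA}, which excludes
monochromatic waves. For the Euclidean monochromatic wave in a box of side $R$, Beliaev,
McAuley and Muirhead bound the variance of the number of components above by
$CR^{(3d+1)/2}$ \cite{BMM4}, and below by $cR^3$ for $d=2$ and suitable levels
\cite{BMM2}. In \cite{BMM4} they suggest the order $R^{d+1}$ and leave the CLT open. On
spheres, the second chaotic component of the Betti numbers, and the resulting variance
lower bound, appear in \cite{GKF}. We know of no published CLT for Betti numbers of
these waves, and of no local limit theorem even for their Euler characteristic.

We prove the local theorem. For example, let $X_\ell$ be the number of components of
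$\{T_\ell\ge u\}\subset\Sp^2$, where $u<0$ or $u\ge1$. Then
$\Var(X_\ell)\sim\sigma_\ell^2=C_u\ell^3$ with $C_u>0$, and along odd $\ell$
\[
\sum_{k\in\Z}\Big|\P(X_\ell=k)-\frac1{\sigma_\ell\sqrt{2\pi}}\,
e^{-(k-\E X_\ell)^2/2\sigma_\ell^2}\Big|\longrightarrow0 .
\]
For even $\ell$ the antipodal symmetry leads to a lattice of span two. Theorem
\ref{main} gives the statement for all Betti numbers, in all dimensions and on all
closed manifolds.

Local limit theorems in stochastic geometry are often obtained by isolating a sum of
independent variables that carries a fixed fraction of the variance, as in \cite{PP}.
Here the field is analytic, and on $\Sp^2$ it has only $2\ell+1$ degrees of freedom
against a variance of order $\ell^3$. We use instead that dilating the field is
equivalent to moving the level, an observation exploited for variance lower bounds in
\cite{BMM2}. We move the level so little that only boundedly many critical values are
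crossed. This shifts the statistic by an almost deterministic amount, at a cost
$O(1/\sigma_\ell)$ in Total Variation. An elementary lemma then propagates regularity
of the law from scale $1$ to scale $\sigma_\ell$. The purely topological arguments that
identify the relevant levels are collected in Appendix \ref{app}.

The argument gives no rate of convergence. It also gives no limit law at level zero,
where the leading variance constant vanishes; there we obtain only Theorem \ref{nodal}.

\subsection{Notation}

We write $\varphi$ for the standard Gaussian density and $H_q$ for the Hermite
polynomials. Homology has coefficients in a fixed field, and $\beta_j$ is the $j$th
Betti number. The constants $c,C>0$ do not depend on $\ell$, and estimates are meant for
large $\ell$. Unless stated otherwise, limits are taken as $\ell\to\infty$.

\section{Motivations and main results}

\subsection{Random hyperspherical harmonics and Riemannian waves}

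We treat two models in dimension $d\ge2$. Each consists of a manifold $M$, frequencies
$\lambda_\ell\to\infty$ and spaces $\mathcal E_\ell$ of real functions.
\begin{itemize}
\item[(S)] $M=\Sp^d$, $\lambda_\ell^2=\ell(\ell+d-1)$, and $\mathcal E_\ell$ is the
eigenspace of $\sqrt{-\Delta}$ with eigenvalue $\lambda_\ell$.
\item[(R)] $M$ is a smooth, closed, connected Riemannian manifold, and
$\mathcal E_\ell$ is spanned by the eigenfunctions of $\sqrt{-\Delta}$ with eigenvalues
in $[\lambda_\ell-\Lambda_\ell,\lambda_\ell]$, where $\Lambda_\ell\to\infty$ and
$\Lambda_\ell=o(\lambda_\ell)$.
\end{itemize}
\emph{From now on all distances on $M$ are multiplied by $\lambda_\ell$}, and we often
drop the index $\ell$. Let $V$ be the rescaled volume and $n=\dim\mathcal E_\ell$. Then
\begin{equation}\label{size}
V\asymp\lambda_\ell^d,\qquad n\ge c\lambda_\ell^{d-1},\qquad n=o(V).
\end{equation}
Given an orthonormal basis $Y_1,\dots,Y_n$ of $\mathcal E_\ell$, the random wave is
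\[
T(x)=\ip a{K_x},\qquad K_x=\sqrt{V/n}\,(Y_1(x),\dots,Y_n(x)),\qquad
a\sim\mathcal N(0,I_n).
\]
In model (S) with $\ell$ even, the \emph{twins} of $x$ are $x$ and $-x$, and we put
$\omega=2$. Otherwise the only twin of $x$ is $x$, and $\omega=1$. In model (S) we
treat the two parities separately, so that $\omega$ is constant.

The local limit of $T$ is Berry's wave $F$. This is the centered Gaussian field on
$\R^d$ with covariance $\kappa(y)=\int_{\Sp^{d-1}}e^{i\xi\cdot y}d\xi$, where $d\xi$ is
the uniform probability measure. We denote by $\P_u$ the law of $F$ given $F(0)=u$ and
$\nabla F(0)=0$, and we set
\[
Q_u(\Phi)=(d/2\pi)^{d/2}\varphi(u)\,\E_u\big[\Phi\,|\det\nabla^2F(0)|\big].
\]

\subsection{Topological statistics}

Fix $\alpha_0,\dots,\alpha_d\in\{-1,0,1\}$ and let
\[
X_\ell(u)=\sum_{j=0}^d\alpha_j\,\beta_j(\{T\ge u\}).
\]
This includes each Betti number, the total Betti number and the Euler characteristic
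$\chi$.

The function $X_\ell$ jumps at critical values, and the direction of the jump may
depend on the field far from the critical point. To describe this, let $x$ be a
non-degenerate critical point of a function $f$, with $f(x)=v$. Its \emph{index} $j$ is
the number of positive eigenvalues of $\nabla^2f(x)$, so maxima have index $0$. In normal
coordinates, an \emph{ascending disc} is a flat $j$-disc centered at $x$, along which
the Hessian at $x$ is positive definite and on which $f>v$ except at $x$. A
\emph{descending disc} is an ascending disc for $-f$.

\begin{definition}\label{decided}
The point $x$ is \emph{$R$-decided, with sign $s$}, in each of the following cases.
\begin{itemize}
\item[(a)] Either $j=0$ or $\alpha_j=-\alpha_{j-1}$. Then $s=\alpha_j$.
\item[(b)] $j\ge1$, and the boundary of an ascending disc bounds in
$B(x,R)\cap\{f>v\}$. Then $s=\alpha_j$.
\item[(c)] $j\ge1$, and the boundary of a descending disc bounds in
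$B(x,R)\cap\{f<v\}$; for $j=d$ this means that the latter set is non-empty. Then
$s=-\alpha_{j-1}$.
\end{itemize}
A level $u$ is \emph{admissible} if, $\P_u$-a.s., the origin is $R$-decided for some
$R<\infty$. For such a level we put $\mathsf c(u)=Q_u(s)$, where $s$ is the sign of the
origin.
\end{definition}

Cases (b) and (c) exclude each other (Lemma \ref{morse}), so the sign is well defined.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
In model {\rm(S)} or {\rm(R)}, let $u\ne0$ be admissible with $\mathsf c(u)\ne0$. Write
$X_\ell=X_\ell(u)$ and $\sigma_\ell^2=u^2\mathsf c(u)^2V^2/(2n)$. Then
$\Var(X_\ell)\sim\sigma_\ell^2$, and
\begin{equation}\label{llt}
\sum_{k\in\omega\Z}\Big|\P(k\le X_\ell<k+\omega)
-\frac{\omega}{\sigma_\ell}\,\varphi\Big(\frac{k-\E X_\ell}{\sigma_\ell}\Big)\Big|
\longrightarrow0 .
\end{equation}
\end{theorem}

The span $\omega$ cannot be dispensed with: when $\omega=2$ the excursion set is a
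double cover, so $\chi$ is even. The hypotheses involve only Berry's wave, and the next
result, proved in Appendix \ref{app}, shows when they hold.

\begin{proposition}\label{levels}
\begin{itemize}
\item[(i)] Almost every level is admissible. If $d=2$, every $u\ne0$ is admissible.
\item[(ii)] For $\chi$, every level is admissible and
$\mathsf c(u)=(2\pi d)^{-d/2}H_d(u)\varphi(u)$.
\item[(iii)] For $\beta_0$, we have $\mathsf c(u)<0$ at every admissible $u<0$.
\item[(iv)] If $d=2$, then $\mathsf c(u)>0$ for $\beta_0$ when $u\ge1$, and
$\mathsf c(u)\ne0$ for $\beta_0+\beta_1$ when $|u|\ge1$.
\end{itemize}
\end{proposition}

In particular, on every closed surface \eqref{llt} holds for the number of components
when $u<0$ or $u\ge1$, and for the Euler characteristic when $u\notin\{0,\pm1\}$. For
$\chi$ on $\Sp^2$ we recover the variance $\frac14(u^3-u)^2\varphi(u)^2\ell^3$ of
\cite{CM}. At level zero we have the following.

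\begin{theorem}\label{nodal}
Let $N_\ell$ be the number of nodal domains of the random spherical harmonic of even
degree $\ell$ on $\Sp^2$. Then $N_\ell$ is a.s.\ odd and $\dTV(N_\ell,N_\ell+2)\to0$.
In particular, $(N_\ell-1)/2$ is asymptotically uniform modulo every fixed integer.
\end{theorem}

\section{Proofs of the main results}

\subsection{On the proofs}

That smoothness of an integer valued law upgrades a CLT to a local theorem goes back to
McDonald \cite{McD}; see also \cite{RR}. The following criterion needs no rate, either
for the smoothness or for the CLT. Condition (H2) is a discrete substitute for the
convergence of the Malliavin covariance to a positive constant, as used in
\cite{BCP,CGR,ADP}.

\begin{lemma}\label{criterion}
Let $Y_\ell$ be integer valued and $\sigma_\ell\to\infty$, and suppose that
$(Y_\ell-m_\ell)/\sigma_\ell\to\mathcal N(0,1)$ in law. Assume:
\begin{itemize}
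\item[\bf(H1)] $\dTV(Y_\ell,Y_\ell+1)\to0$;
\item[\bf(H2)] for every $\eta>0$ there are an integer $h\ge1$ and integer valued
variables $Y'_\ell$ with
\[
\limsup\E|Y'_\ell-Y_\ell-h|\le\eta h,\qquad \dTV(Y_\ell,Y'_\ell)=O(1/\sigma_\ell).
\]
\end{itemize}
Then $\sum_k|\P(Y_\ell=k)-g(k)|\to0$, where
$g(k)=\sigma_\ell^{-1}\varphi((k-m_\ell)/\sigma_\ell)$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $\ell^1(\Z)$, and $\pi(k)=\P(Y=k)$. Let
$\pi_L(k)=L^{-1}\P(k-L<Y\le k)$ be the average of $L$ consecutive translates of $\pi$.
Fix $\eta$ and put
\[
r(k)=h^{-1}\big(\P(Y\le k)-\P(Y'\le k)\big).
\]
Replacing $Y'$ by $Y+h$ turns $r$ into $\pi_h$, so $\|r-\pi_h\|\le h^{-1}\E|Y'-Y-h|$.
By (H1), $\|\pi_h-\pi\|\to0$. Hence $\limsup\|r-\pi\|\le\eta$. On the other hand,
\[
\|r-r(\cdot-1)\|=2h^{-1}\dTV(Y,Y')\le C_\eta/\sigma_\ell .
\]
For $L=\lfloor\delta\sigma_\ell\rfloor$ it follows that
$\limsup\|\pi-\pi_L\|\le2\eta+C_\eta\delta$.

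The CLT gives $\sigma_\ell\pi_L(k)=\delta^{-1}\int_{z-\delta}^z\varphi+o(1)$ uniformly
in $k$, where $z=(k-m_\ell)/\sigma_\ell$. Since $\pi_L$ has mass one, Scheff\'e's
argument yields $\limsup\|\pi_L-g\|\le\delta\int|\varphi'|$. Let $\delta\to0$ and then
$\eta\to0$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{nodal}}

We need three propositions. The first two are proved in Section \ref{micro} and the
third in Section \ref{chaos}. In the first two, and throughout Section \ref{micro}, we
exclude the case of $u=0$ in model (S) with $\ell$ odd.

\begin{proposition}\label{unit}
Suppose that with positive $\P_u$-probability the origin is $R$-decided for some $R$,
with non-zero sign. Then $\dTV(X_\ell(u),X_\ell(u)+\omega)\to0$.
\end{proposition}

\begin{proposition}\label{drift}
If $u$ is admissible, there is $C$ such that for every $\theta\in\R$
\[
\limsup\E\big|X_\ell(u-\theta/V)-X_\ell(u)-\theta\,\mathsf c(u)\big|\le C\sqrt{|\theta|}.
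\]
\end{proposition}

\begin{proposition}\label{reduction}
If $u\ne0$ is admissible, then $X_\ell(u)\in L^2(\P)$ and
\[
\Big\|X_\ell(u)-\E X_\ell(u)-\frac{u\,\mathsf c(u)V}{2n}\,(|a|^2-n)\Big\|_2
=o(V/\sqrt n).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{reduction} gives the variance asymptotics. It also gives the CLT for
$Y=\lfloor X_\ell(u)/\omega\rfloor$, with centering $\E X_\ell/\omega$ and scale
$\sigma_\ell/\omega$. Since $\mathsf c(u)\ne0$, Proposition \ref{unit} gives (H1).

For (H2), take $\theta=\omega h/\mathsf c(u)$, $u'=u-\theta/V$ and
$Y'=\lfloor X_\ell(u')/\omega\rfloor$. By Proposition \ref{drift},
$\limsup\E|Y'-Y-h|\le1+C\sqrt h$, which is at most $\eta h$ for large $h$. Now
$\{T\ge u'\}=\{(u/u')T\ge u\}$, so $Y'$ is the same function of $(u/u')a$ as $Y$ is of
$a$. By Pinsker's inequality,
\[
\dTV(Y,Y')\le\dTV\big(a,(u/u')a\big)\le C\sqrt n\,|u/u'-1|=O(\sqrt n/V)
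=O(1/\sigma_\ell).
\]
Lemma \ref{criterion} gives \eqref{llt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nodal}]
The number of nodal lines is $N_\ell-1=(\beta_0+\beta_1)(\{T\ge0\})$. Suppose that a
nodal line is invariant under the antipodal map. By Brouwer's theorem the map exchanges
its two sides. This is impossible, because $T$ is even and changes sign across the line.
So the lines come in pairs, and $N_\ell$ is odd. The hypothesis of Proposition
\ref{unit} at $u=0$ is checked in Appendix \ref{examples}, and the theorem follows.
\end{proof}

\section{Background on Gaussian random fields}

\subsection{Covariance structure}

Let $D(x,y)$ be the distance from $y$ to $\{x,-x\}$ in model (S), and from $y$ to $x$
in model (R). We use the following facts.
\begin{itemize}
\item[\bf(P1)] $\int_MK_x\,dx=0$. If $h=\ip v{K_\cdot}$, then $\int_Mh^2=(V/n)|v|^2$ and
\[
\int_M\sup_{B(x,R)}(h^2+|\nabla h|^2)\,dx\le C_R\frac Vn|v|^2 .
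\]
\item[\bf(P2)] The derivatives of $T$ of any fixed order have bounded variance. For any
points $x_\ell$ and orthonormal frames at them, $T\circ\exp_{x_\ell}\to F$ in law in
$C^\infty_{\rm loc}(\R^d)$.
\item[\bf(P3)] $\lim_{L\to\infty}\limsup_\ell\sup_{D(x,y)\ge L}|\ip{K_x}{K_y}|=0$.
\end{itemize}
Property (P1) follows from orthonormality and elliptic regularity. In model (S), the
other two follow from \cite[Theorems 7.32.2 and 8.1.1]{Sz}. In model (R) they follow
from H\"ormander's asymptotics for the spectral function \cite[Theorem 4.4]{Ho}, whose
uniform remainder contributes $O(1/\Lambda_\ell)$ to the covariance; see also
\cite[Section 2]{SW}. By duality, (P1) gives
\begin{equation}\label{bessel}
\Big|\int_MK_x\,g(x)\,dx\Big|^2\le\frac Vn\int_Mg^2 .
\end{equation}

By interpolation with (P2), property (P3) extends to derivatives of the covariance. Put
$J_x=(T(x),\nabla T(x))$. Then there is $L_0$ such that the covariance matrix of
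$(J_x,J_y)$ is at least $cI$ when $D(x,y)\ge L_0$. If $D(x_\ell,y_\ell)\to\infty$, the
fields around $x_\ell$ and $y_\ell$ converge jointly to independent copies of $F$.

\begin{lemma}\label{nondeg}
For distinct $y_1,\dots,y_m$, the vector $(F(y_j),\nabla F(y_j))_{j\le m}$ is
non-degenerate. So is $(F(0),\nabla F(0),\nabla^2F(0)\nu)$ for every unit vector $\nu$.
Under $\P_u$, a.s.\ the origin is a non-degenerate critical point and no other critical
point has value $\pm u$.
\end{lemma}

\begin{proof}
A linear relation in the first vector reads $\sum_jA_j(\xi)e^{i\xi\cdot y_j}=0$ on
$\Sp^{d-1}$, with $A_j$ affine. Take a $2$-plane, identified with $\mathbb C$, on which
the $y_j$ have distinct projections $z_j$. At a point $\xi=w$ of its unit circle,
$\xi\cdot y_j=(w\bar z_j+z_j/w)/2$, and the relation extends analytically to all
$w\ne0$. The exponentials $e^{iw\bar z_j/2}$ are linearly independent over the functions
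meromorphic at infinity. Hence the $A_j$ vanish on a dense family of great circles, so
they are zero.

A relation in the second vector reads
$b_0+b_1\cdot\xi+(b_2\cdot\xi)(\nu\cdot\xi)=0$. Parity gives $b_1=0$, taking
$\xi\perp\nu$ gives $b_0=0$, and then $b_2=0$.

Under $\P_u$, the Hessian at $0$ has a density on the symmetric matrices of trace $-u$,
so it is a.s.\ invertible. The last claim is Bulinskaya's lemma
\cite[Proposition 6.11]{AW}, which applies by the first claim.
\end{proof}

\subsection{Morse theory}

\begin{lemma}\label{morse}
Cases {\rm(b)} and {\rm(c)} of Definition \ref{decided} exclude each other. There is a
Borel function $s(x)=s(x;a)\in[-1,1]$ on the critical points of $T$ with the following
properties. It equals the sign of $x$ whenever $x$ is $R$-decided, with $R$ below the
injectivity radius. If all critical points with value $v$ are non-degenerate, then
\begin{equation}\label{jump}
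X_\ell(v-0)-X_\ell(v+0)=\sum_{x:\,J_x=(v,0)}s(x).
\end{equation}
\end{lemma}

\begin{proof}
Up to homotopy, lowering the level through $v$ attaches an ascending disc at each
critical point. Attach these one at a time. A $j$-disc raises $\beta_j$ by one if its
boundary already bounds, and otherwise it lowers $\beta_{j-1}$ by one. Let $s(x)$ be the
resulting change of $X_\ell$, averaged over all orders of attachment. Then \eqref{jump}
holds, and $s(x)$ is as claimed in cases (a) and (b).

In case (c), the descending disc closes up to a cycle $z^-\subset\{T<v\}\cup\{x\}$ that
bounds in $B(x,R)$. (If $j=d$, take $z^-=x-y$ with $T(y)<v$.) Suppose that the boundary
of an ascending disc bounds in $\{T\ge v\}\setminus\{x\}$. We then get a cycle $z^+$
meeting $z^-$ only at $x$, transversally. This is impossible, since a cycle and a
boundary have intersection number zero. So (b) fails, and the disc lowers $\beta_{j-1}$
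in every order of attachment.

At levels containing a degenerate critical point, let $s$ be the sign at decided points
and $0$ elsewhere.
\end{proof}

\subsection{Kac--Rice measures}

Let $p_x(v)$ be the density of $J_x$ at $(v,0)$, let $\P_{x,v}$ be the law of $a$ given
$J_x=(v,0)$, and put
$Q_{x,v}(\Phi)=p_x(v)\E_{x,v}[\Phi\,|\det\nabla^2T(x)|]$. The Kac--Rice formula states
that
\begin{equation}\label{KR}
\E\sum_{x:\,\nabla T(x)=0}\Phi(x,a)=\int_M\int_\R Q_{x,v}(\Phi(x,\cdot))\,dv\,dx .
\end{equation}
This is \cite[Theorem 6.4]{AW} for continuous $\Phi$. It extends to Borel $\Phi\ge0$
because both sides define measures.

Let $\hat K_x$ be the vector in the span of $K_x$ and $\nabla K_x$ for which
$G_x=\ip{\hat K_x}{K_\cdot}$ satisfies $G_x(x)=1$ and $\nabla G_x(x)=0$. Then
$|\hat K_x|\le C$, so $G_x$ and its derivatives are bounded. If $T$ is sampled from
$\P_{x,u}$, then
\[
T^\tau=T+\tau G_x
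\]
is a sample from $\P_{x,u+\tau}$. By (P2) and Gaussian regression, if $v_\ell\to u$ then
the law of $T\circ\exp_x$ under $\P_{x,v_\ell}$ tends to $\P_u$, uniformly in $x$. The
Hessian at $x$ has bounded moments of every order under these laws.

Give $E_R=\{f\in C^2(\bar B(0,R)):\nabla f(0)=0\}$ an $O(d)$-invariant norm. A
\emph{mark} is a Lipschitz, $O(d)$-invariant function $\psi:E_R\to[0,1]$. At a critical
point $x$ we write $\psi_x=\psi(T\circ\exp_x)$.

For $\eps\in\{-1,0,1\}$, let $O_R^\eps\subset E_R$ be the set of functions for which the
origin is $R$-decided with sign $\eps$. These sets are disjoint. They are open, because
the discs and the compact chains in Definition \ref{decided} remain valid under small
perturbations in $E_R$. Define the marks
\begin{equation}\label{marks}
\psi^\eps=\min\{1,N\operatorname{dist}(\cdot,E_R\setminus O_R^\eps)\},\qquad
\bar\psi=1-\psi^{-1}-\psi^0-\psi^1 .
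\end{equation}
By Lemma \ref{morse},
\begin{equation}\label{local}
|s(x)-\psi^1_x+\psi^{-1}_x|\le\bar\psi_x .
\end{equation}
If $u$ is admissible, the same bound holds for $F$, and $\E_u\bar\psi$ and
$Q_u(\bar\psi)$ tend to $0$ as $N\to\infty$ and then $R\to\infty$. So at an admissible
level, $s(x)$ can be treated as a bounded continuous function of the local field when
passing to the limit.

\section{Critical values in microscopic windows}\label{micro}

Fix $\theta>0$ and put $\delta=\theta/V$.

\subsection{Proof of Proposition \ref{drift}}

\begin{lemma}\label{near}
Fix $L$. With $\P_{x,u}$-probability tending to one, uniformly in $x$, the following
holds for all $|\tau|\le\delta$: every critical point $y$ of $T^\tau$ with
$D(x,y)\le L$ and $|T^\tau(y)-u|\le\delta$ is a twin of $x$.
\end{lemma}

\begin{proof}
Take any sequence $x_\ell$. By Skorokhod's theorem we may assume that
$T\circ\exp_{x_\ell}\to f$ a.s.\ in $C^2(\bar B(0,L))$, where $f$ has law $\P_u$.
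Suppose that the claim fails along a subsequence. After applying the antipodal map if
needed, we obtain critical points $y_\ell\ne0$ of $T^{\tau_\ell}\circ\exp_{x_\ell}$ in
$\bar B(0,L)$, with values tending to $\pm u$. (For odd $\ell$ in model (S), the point
$-x$ is not a counterexample, because its value is close to $-u\ne u$.) By Lemma
\ref{nondeg}, $y_\ell\to0$. But $0$ is also a critical point of these functions, which
contradicts $\det\nabla^2f(0)\ne0$.
\end{proof}

\begin{lemma}\label{lln}
Let $I$ be $(u-\delta,u)$ or $(u,u+\delta)$, and let $\psi$ be a mark. Let $W$ be the
sum of $\psi_x$ over the critical points with $T(x)\in I$. Then
$\E W\to\theta Q_u(\psi)$ and
\[
\limsup\E|W-\theta Q_u(\psi)|\le\sqrt{2\theta Q_u(\psi)} .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{KR}. Call a critical point $x$ with value in $I$
\emph{isolated} if every critical point $y$ with value in $I$ and $D(x,y)\le L_0$ is a
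twin of $x$. Let $\tilde W$ be the sum restricted to isolated points. By \eqref{KR},
Lemma \ref{near} and Cauchy--Schwarz, $\E(W-\tilde W)\to0$. Moreover,
\[
\tilde W^2\le2W+\sum_{D(x,y)>L_0}\psi_x\psi_y,
\]
where the sum runs over pairs of critical points with values in $I$.

By the two-point Kac--Rice formula, the mean of this sum is the integral of
\[
p_{x,y}(v,v')\,\E\big[\psi_x\psi_y\,|\det\nabla^2T(x)\det\nabla^2T(y)|
\ \big|\ J_x=(v,0),\,J_y=(v',0)\big]
\]
over $v,v'\in I$ and $D(x,y)>L_0$. Here $p_{x,y}$ is the density of $(J_x,J_y)$ at the
conditioning value. The integrand is bounded, by the choice of $L_0$. It tends to
$Q_u(\psi)^2$ uniformly on the pairs with $D(x,y)\ge\sqrt{\lambda_\ell}$, and the other
pairs have measure $o(V^2)$. So the mean tends to $\theta^2Q_u(\psi)^2$. Hence
$\limsup\Var(\tilde W)\le2\theta Q_u(\psi)$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
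The function $T$ is a.s.\ Morse. By \eqref{jump}, each of $X_\ell(u-\delta)-X_\ell(u)$
and $X_\ell(u)-X_\ell(u+\delta)$ is the sum $S$ of $s(x)$ over the critical points with
value in the corresponding window $I$. Apply Lemma \ref{lln} to the three marks in
\eqref{local}. This gives
\[
\limsup\E|S-\theta\,\mathsf c(u)|\le2\sqrt{2\theta Q_u(1)}+2\theta Q_u(\bar\psi).
\]
The last term can be made arbitrarily small.
\end{proof}

\subsection{Proof of Proposition \ref{unit}}

We push one critical value across $u$, in the spirit of the exchangeable pairs of
\cite{RR}. Critical points close to the level also serve as a source of randomness in
\cite{NS2}. Although the perturbation $G_x$ decays slowly, it is unlikely to push any
other critical value across $u$.

\begin{lemma}\label{far}
With $\P_{x,u}$-probability tending to one, uniformly in $x$, the following holds for
all $|\tau|\le\delta$: every critical point of $T^\tau$ with value $u$ is a twin of $x$.
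\end{lemma}

\begin{proof}
By Lemma \ref{near} we need only consider the points $y$ with $D(x,y)\ge L_0+3$. Cover
them by $O(V)$ unit balls $B_i$ with bounded overlap, and put
$\zeta_i=\delta(\delta+\sup_{B_i}|G_x|)$. By Cauchy--Schwarz and (P1),
\[
\sum_i\zeta_i\le C\delta\,(\delta V+V/\sqrt n)=O(n^{-1/2}).
\]
By (P2), the Borell--TIS inequality and a union bound, $\sup_M|\nabla^2T|\le\log V$ with
probability tending to one. We work on this event.

Suppose that $T^\tau$ has a critical point $y\in B_i$ with value $u$. Then
$|T(y)-u|\le\zeta_i$ and $|\nabla T(y)|\le C\delta\le C\sqrt{\zeta_i}$. Hence
\[
|T-u|\le C\zeta_i\log V,\qquad|\nabla T|\le C\sqrt{\zeta_i}\log V
\]
throughout $B(y,\sqrt{\zeta_i})$, a ball of volume at least $c\zeta_i^{d/2}$. For
$z\in2B_i$ the conditional density of $J_z$ is bounded. So the set of points of $2B_i$
satisfying these two inequalities has mean volume at most
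$C\zeta_i^{1+d/2}(\log V)^{d+1}$. By Markov's inequality, such a point $y$ exists with
probability at most $C\zeta_i(\log V)^{d+1}$. The sum over $i$ tends to zero by
\eqref{size}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unit}]
Choose $\eps=\pm1$ and a mark $\psi=\psi^\eps$ as in \eqref{marks} such that
$b=Q_u(\psi)>0$. Let $W^+$ and $W^-$ be the sums in Lemma \ref{lln} for the windows
above and below $u$. Write $X=X_\ell(u)$, let $X^\tau$ be the same statistic of
$T^\tau$, and put
\[
Z_\tau=p_x(u+\tau)\,|\det\nabla^2T^\tau(x)|\,\psi(T^\tau\circ\exp_x).
\]
For $g:\Z\to[0,1]$, formula \eqref{KR} gives
\begin{equation}\label{swap}
\E[W^+g(X)]-\E[W^-g(X+\eps\omega)]
=\int_M\!\int_0^\delta\E_{x,u}\big[Z_\tau g(X^\tau)-Z_{-\tau}g(X^{-\tau}+\eps\omega)\big]
d\tau\,dx .
\end{equation}
Since $|Z_\tau-Z_0|\le C\delta(1+|\nabla^2T(x)|)^d$, replacing $Z_{\pm\tau}$ by $Z_0$
costs $o(1)$.

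On the event of Lemma \ref{far}, $u$ is a regular value of $T^\tau$ for
$0<|\tau|\le\delta$. So $X^\tau$ is constant on each side of $\tau=0$. If also $Z_0>0$,
the critical points of $T$ at level $u$ are the $\omega$ twins of $x$, and each is
decided with sign $\eps$. By \eqref{jump}, $X^\tau=X^{-\tau}+\eps\omega$ for
$0<\tau\le\delta$. As $Z_0$ is bounded in $L^2$ and $V\delta=\theta$, the right side of
\eqref{swap} tends to zero, uniformly in $g$.

Finally, use Lemma \ref{lln} to replace $W^\pm$ by $\theta b$ on the left side. We obtain
\[
\theta b\,\limsup\dTV(X,X+\omega)\le2\sqrt{2\theta b}.
\]
Let $\theta\to\infty$.
\end{proof}

\section{Reduction to the second chaos}\label{chaos}

We now prove Proposition \ref{reduction}. Write $X=X_\ell(u)$ with $u\ne0$, and define
signed measures on $\R^n$ by $\mu_x(\Phi)=Q_{x,u}(s(x)\Phi)$. The number of critical
points bounds $|X|$, so \eqref{KR} shows that $\E[|X|e^{t|a|}]<\infty$ for every $t$.
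Let $\mathcal C_q$ be the $q$th Wiener chaos of $a$. Define $X[q]$ and $\mu_x[q]$ in
$\mathcal C_q$ by
\[
\E[X[q]P]=\E[XP],\qquad \E[\mu_x[q]P]=\mu_x(P)\qquad(P\in\mathcal C_q).
\]

\subsection{The gradient and the high chaoses}

The next two lemmas are closely related to the covariance formula of \cite{BMM4} and to
the diagonal estimates proved there. Keeping the gradient as a vector lets us use (P1)
in place of the absolute value of the covariance.

\begin{lemma}\label{gradient}
For every $q\ge0$, $\nabla_aX[q+1]=\int_MK_x\,\mu_x[q]\,dx$.
\end{lemma}

\begin{proof}
Fix $e\in\R^n$ and $t>0$. For a.e.\ $a$, the point $(u,0)$ is a regular value of the
map $(x,\tau)\mapsto J_x(a+\tau e)$ on $M\times[0,t]$. The Jacobian at a preimage is
$|\ip e{K_x}\det\nabla^2T(x)|$.

A non-degenerate critical value is locally a smooth function of the coefficient vector,
with gradient $K_x$. If two of them equal $u\ne0$, then either $K_x=K_y$ or these two
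vectors are linearly independent. The second alternative occurs on a countable union of
submanifolds of codimension two, which a.e.\ segment avoids. Thus critical values that
cross $u$ simultaneously do so in the same direction. By \eqref{jump},
\[
X(a+te)-X(a)=\sum_{(x,\tau):\,J_x(a+\tau e)=(u,0)}
\operatorname{sgn}\ip e{K_x}\;s(x;a+\tau e).
\]
For a polynomial $P$, put $P_\tau(a)=P(a-\tau e)\exp(\tau\ip ae-\tau^2|e|^2/2)$.
Multiply the last identity by $P(a)$, apply the Kac--Rice formula and translate the
Gaussian measure. This gives
\[
\E[X(P_t-P)]=\int_0^t\int_M\ip e{K_x}\,\mu_x(P_\tau)\,dx\,d\tau .
\]
Differentiating at $t=0$, we get
$\E[X(\ip aeP-\partial_eP)]=\int_M\ip e{K_x}\mu_x(P)\,dx$. For $P\in\mathcal C_q$ the
left side is $\E[P\,\partial_eX[q+1]]$.
\end{proof}

\begin{lemma}\label{tail}
We have $X\in L^2(\P)$, and $\sum_{q\ge m}\|X[q]\|_2^2\le Cm^{-1/4}V^2/n$ for $m\ge2$.
\end{lemma}

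\begin{proof}
Let $1/2\le t<1$, and let $\gamma$ be the law of $a$. Let $g_x$ be the density, with
respect to $\gamma$, of the image of $\mu_x\otimes\gamma$ under
$(b,a')\mapsto\sqrt t\,b+\sqrt{1-t}\,a'$. Define $\bar g_x$ in the same way from
$Q_{x,u}$. Then $|g_x|\le\bar g_x$, and $g_x$ has chaotic components $t^{q/2}\mu_x[q]$
by Mehler's formula.

Partition $M$ into the Voronoi cells $A$ of a maximal $r_0/2$-separated set, where $r_0$
is a small constant. By (P1), $\sum_A\sup_{x\in A}\ip e{K_x}^2\le CV/n$ for every unit
vector $e$. Lemma \ref{gradient} and Cauchy--Schwarz therefore give
\begin{equation}\label{cells}
\sum_{q\ge1}qt^{q-1}\|X[q]\|_2^2=\E\Big|\int_MK_xg_x\,dx\Big|^2
\le C\frac Vn\sum_A\int_{A\times A}\E[\bar g_x\bar g_y]\,dx\,dy .
\end{equation}

Let $T'=tT+\sqrt{1-t^2}\,T''$, where $T''$ is an independent copy of $T$, and let $J'_y$
be the jet of $T'$. By symmetry of the Mehler kernel, $\E[\bar g_x\bar g_y]$ is the
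density of $(J_x,J'_y)$ at $z=(u,0,u,0)$ times the conditional mean of
$|\det\nabla^2T(x)\det\nabla^2T'(y)|$. Let $\Sigma$ be the covariance matrix of
$(J_x,J'_y)$ and $\zeta^2=\ip z{\Sigma^{-1}z}$. The Hessians have conditional means
$O(\zeta)$ and bounded conditional variances. Hence
\[
\E[\bar g_x\bar g_y]\le C(\det\Sigma)^{-1/2}e^{-\zeta^2/2}(1+\zeta)^{2d}
\le C(\det\Sigma)^{-1/2}.
\]
To bound the determinant, note that
\[
\Cov(J'_y\mid J_x)=t^2\Cov(J_y\mid J_x)+(1-t^2)\Cov(J_y)\ge c(1-t)I .
\]
If $y=\exp_x(r\nu)$ with $|\nu|=1$, then
$\nabla T(y)=\nabla T(x)+r\nabla^2T(x)\nu+O(r^2)$ in $L^2(\P)$, in a parallel frame. By
(P2) and Lemma \ref{nondeg}, $\Cov(\nabla T(y)\mid J_x)\ge cr^2I$ for $r\le r_0$. So the
gradient block of $\Cov(J'_y\mid J_x)$ is at least $c(1-t+r^2)I$, and its Schur
complement is at least $c(1-t)$. Thus
\[
\det\Sigma\ge c(1-t)(1-t+r^2)^d .
\]

The right side of \eqref{cells} is therefore at most
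\[
C\frac{V^2}n(1-t)^{-1/2}\int_0^{r_0}\frac{r^{d-1}\,dr}{(1-t+r^2)^{d/2}}
\le C\frac{V^2}n(1-t)^{-3/4}.
\]
Integrating over $1-1/m<t<1$ gives the stated bound. In particular $\sum_qX[q]$
converges in $L^2$. Its difference with $X$ is orthogonal to all polynomials and is
integrable against every $e^{t|a|}$, so it vanishes.
\end{proof}

\subsection{Proof of Proposition \ref{reduction}}

By Lemma \ref{tail} it is enough to treat each chaos separately. We use Lemma
\ref{gradient} together with $\E|\nabla_aP|^2=q\|P\|_2^2$ for $P\in\mathcal C_q$.

\medskip\noindent\textbf{First chaos.}
By \eqref{local}, $\mu_x(1)\to\mathsf c(u)$ uniformly in $x$. Since $\int K_x\,dx=0$,
inequality \eqref{bessel} gives $\|X[1]\|_2=o(V/\sqrt n)$.

\medskip\noindent\textbf{Second chaos.}
Write $\mu_x[1]=\ip a{m_x}$. We claim that
\begin{equation}\label{radial}
\sup_x|m_x-u\,\mathsf c(u)K_x|\to0 .
\end{equation}
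Take points $x=x_\ell$ and unit vectors $e=e_\ell$. Along a subsequence,
$(\ip ae,T\circ\exp_x)$ converges in law to a centered Gaussian pair $(Z,F)$. By
regression and \eqref{local}, $\ip{m_x}e=\mu_x(\ip ae)$ tends to $Q_u(sZ)$.

The functional $Z\mapsto Q_u(sZ)$ vanishes on centered variables independent of $F$. On
the Gaussian space of $F$ it is linear, bounded and rotation invariant. In the spectral
representation this space consists of $L^2$ functions on $\Sp^{d-1}$, so its only
invariant elements are the multiples of $F(0)$. Evaluating at $Z=F(0)$ identifies the
multiple, and we find
\[
Q_u(sZ)=u\,\mathsf c(u)\,\E[ZF(0)]=u\,\mathsf c(u)\lim\ip{K_x}e .
\]
This proves \eqref{radial}. Now $\int_MK_xT(x)\,dx=(V/n)a$. So by \eqref{bessel},
$\nabla_aX[2]=u\,\mathsf c(u)(V/n)a+o(V/\sqrt n)$ in $L^2$. This is the gradient of the
main term in Proposition \ref{reduction}.

\medskip\noindent\textbf{Higher chaoses.}
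Fix $q\ge2$ and $\eta>0$. Approximate $s\,|\det\nabla^2F(0)|$ within $\eta$ in
$L^2(\P_u)$ by $\Psi(F(y_1),\dots,F(y_m))$, where $\Psi$ is bounded and continuous and
the $y_i$ are distinct and non-zero. Choose a Borel field of frames on $M$, and put
\[
\Psi_x=\Psi\big((T(\exp_xy_i))_{i\le m}\big),\qquad
\tilde\mu_x(\Phi)=p_x(u)\,\E_{x,u}[\Psi_x\Phi].
\]
By \eqref{local}, for large $\ell$ the distance in $L^2(\P_{x,u})$ between
$s(x)|\det\nabla^2T(x)|$ and $\Psi_x$ is at most $2\eta$, uniformly in $x$.

For $P\in\mathcal C_q$, the function $\E[P^2\mid J_x=\cdot\,]$ is a non-negative
polynomial of degree at most $2q$ in $d+1$ variables. Equivalence of norms on such
polynomials gives $\E_{x,u}P^2\le C_q\E P^2$. Hence
$\|\mu_x[q]-\tilde\mu_x[q]\|_2\le C_q\eta$ and $\|\tilde\mu_x[q]\|_2\le C$. By
\eqref{bessel}, replacing $\mu_x$ by $\tilde\mu_x$ in Lemma \ref{gradient} costs at most
$C_q\eta V/\sqrt n$ in $L^2$.

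Let $S_x\subset\R^n$ be spanned by $K_x$, the components of $\nabla K_x$, and the
vectors $K_{\exp_xy_i}$. Let $\Pi_x$ be the orthogonal projection onto $S_x$, and put
$\rho(x,y)=\|\Pi_x\Pi_y\|\le1$. The measure $\tilde\mu_x$ is the product of a measure on
$S_x$ and the standard Gaussian measure on $S_x^\perp$. So $\tilde\mu_x[q]$ depends only
on $\Pi_xa$, and
\[
\big|\E\big[\tilde\mu_x[q]\,\tilde\mu_y[q]\big]\big|\le C\rho(x,y)^q\le C\rho(x,y)^2 .
\]
The Gram matrices of the spanning vectors are bounded below, by (P2) and Lemma
\ref{nondeg}. Thus $\rho(x,y)^2\le C\sum\ip v{v'}^2$, where $v$ and $v'$ run over the
spanning vectors at $x$ and $y$. By (P1), $\int_M\rho(x,y)^2dy\le CV/n$. For every $L$
we get
\[
\E\Big|\int_MK_x\,\tilde\mu_x[q]\,dx\Big|^2
\le C\iint|\ip{K_x}{K_y}|\,\rho(x,y)^2\,dx\,dy
\le CL^dV+C\frac{V^2}n\sup_{D(x,y)\ge L}|\ip{K_x}{K_y}| .
\]
By (P3) and $n=o(V)$, the left side is $o(V^2/n)$. Since $\eta$ was arbitrary,
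$\|X[q+1]\|_2=o(V/\sqrt n)$. This completes the proof. \qed

\appendix
\section{Appendix A}\label{app}

We prove Proposition \ref{levels} and verify the condition used for Theorem \ref{nodal}.
Closely related planar arguments, on saddles with four long arms and on the sign of the
derivative of the component density, are in \cite{BMM1}.

\subsection{Admissible levels}

\textbf{Almost every level.}
Let $B=\bar B(0,R/3)$. By Lemma \ref{nondeg} and Bulinskaya's lemma, a.s.\ $F$ has no
critical point on $\partial B$, and $F|_B$ and $F|_{\partial B}$ are Morse with all
their critical values distinct. Let $\tilde\beta$ be the total reduced Betti number,
with $\tilde\beta(\emptyset)=1$, and put
\[
\Gamma(v)=\tilde\beta(B\cap\{F\ge v\})-\tilde\beta(B\cap\{F\le v\}).
\]
As $v$ decreases from $+\infty$ to $-\infty$, $\Gamma$ goes from $1$ to $-1$. At a
boundary critical value each of the two sets changes by at most one cell, so $\Gamma$
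changes by at most $2$.

At an interior critical value, the first term contributes $+1$ if the ascending sphere
bounds in $B\cap\{F>v\}$, and $-1$ otherwise. The second term, including its minus sign,
behaves in the same way with respect to the descending sphere. The two spheres cannot
both bound, by the intersection argument in Lemma \ref{morse}. So $\Gamma$ does not
increase, and it drops by $2$ if the critical point is not $R$-decided.

The number of critical points in $B$ that are not $R$-decided is therefore at most one
plus the number of critical points of $F|_{\partial B}$. The latter has mean
$O(R^{d-1})$. By the Kac--Rice formula and stationarity,
\[
\int_\R Q_v(\text{the origin is not $R$-decided})\,dv\le C/R .
\]
Letting $R\to\infty$ shows that almost every level is admissible.

\medskip\noindent\textbf{The planar case.}
Let $d=2$ and $u\ne0$. By regression, a sample of $\P_u$ has the form $f=F+h$, where the
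random function $h$ tends to $0$ at infinity. By ergodicity $f$ is unbounded below, so
extrema are decided. For saddles we may assume $u>0$, by symmetry.

Muirhead, Rivera and Vanneuville \cite[Theorem 1.3]{MRV} prove that, for every $v>0$,
all components of $\{F\ge v\}$ are a.s.\ bounded. Outside a large disc we have
$\{f\ge u\}\subset\{F\ge u/2\}$, and only finitely many components of the latter set
meet the disc. So the components of $\{f\ge u\}$ are bounded. By Lemma \ref{nondeg}, the
component of $\{f=u\}$ through a saddle at the origin is then a figure eight.

Each of its two loops uses two adjacent branches at the saddle. Push one loop slightly
to the side away from the sector between these branches. This gives a path in $\{f>u\}$
or in $\{f<u\}$ joining two opposite sectors. So (b) or (c) holds for some $R$, and (i)
is proved.

\subsection{The constant $\mathsf c(u)$}\label{examples}

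For $\chi$ we are always in case (a), and $s\,|\det\nabla^2F(0)|=\det(-\nabla^2F(0))$.
Statement (ii) is then the classical formula for the Euler characteristic density
\cite[Section 11.7]{AT}.

For the remaining statements we use the following principle. Let $f$ be the Fourier
transform of a finite Hermitian measure on $\Sp^{d-1}$, with $f(0)=u$ and
$\nabla f(0)=0$. Then $f$ is a local limit of Cameron--Martin functions of $F$ with the
same value and gradient at $0$. So $f$ lies in the support of $\P_u$. Since being
decided is an open condition, one example of a given type shows that this type has
positive $Q_u$-measure.

\medskip\noindent\textbf{Proof of (iii).}
As $\Delta F=-F$, there are no maxima at a level $u<0$. Hence $s\le0$ for $\beta_0$, and
we need one example of index $1$ and type (c).

Let $r_1$ be the first positive zero of the Bessel function $J_{d/2}$. On the sphere
$|y|=r_1$ the radial function $\kappa$ has a negative minimum, non-degenerate in the
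radial direction. The functions $J_{d/2+1}$ and $J_{d/2+2}$ do not vanish at $r_1$,
because first zeros increase with the order. So there is a Fourier--Bessel sum $h$ whose
restriction to this sphere is $Z_2+Z_3$, where $Z_m$ is the zonal harmonic of degree $m$
equal to $1$ at the pole. The pole is the unique global maximum of $Z_2+Z_3$, and it is
non-degenerate.

For small $\eps>0$, the radial minima of $f=\kappa+\eps h$ near $|y|=r_1$ form a sphere
$\Sigma$. On it $f=\kappa(r_1)+\eps(Z_2+Z_3)+O(\eps^2)$ in $C^2$. So $f|_\Sigma$ has a
unique global maximum $x$, which is a non-degenerate critical point of $f$ of index $1$.
Its descending sphere bounds in $\{f<f(x)\}$, by means of the rest of $\Sigma$.
Translate $x$ to the origin and multiply by $u/f(x)>0$.

\medskip\noindent\textbf{Proof of (iv).}
Let $d=2$ and $u>0$, and let $b(u)$ be the $Q_u$-measure of the saddles of type (b). The
previous example, with its sign reversed, shows that $b(u)>0$. There are no minima at
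level $u$. Comparing signs with those for $\chi$, we get
\[
\mathsf c_{\beta_0}(u)=\frac{(u^2-1)\varphi(u)}{4\pi}+b(u),\qquad
\mathsf c_{\beta_0+\beta_1}(u)=\mathsf c_{\beta_0}(u)+b(u).
\]
Both are positive for $u\ge1$. The symmetry $F\mapsto-F$ shows that
$\mathsf c_{\beta_0+\beta_1}$ is odd.

\medskip\noindent\textbf{Level zero.}
Let $f_0(y)=\sin(y_1/\sqrt2)\sin(y_2/\sqrt2)$. It is positive inside the square
$[0,\sqrt2\pi]^2$ and negative inside the four squares sharing a side with it. By Lemma
\ref{nondeg} there is a Cameron--Martin function $h$ with $h(0)=0$ and $\nabla h(0)=0$
that is negative at the other three corners. For small $\eps>0$, the two negative
sectors of $f_0+\eps h$ at the origin are joined by a negative path through these three
corners. So the origin is a saddle of type (c) at level $0$, with sign $-1$ for
$\beta_0+\beta_1$. This is the hypothesis of Proposition \ref{unit} required for Theorem
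\ref{nodal}.

\end{document}
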